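\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}

\title[Endpoint Strichartz inequality]{The endpoint Strichartz inequality for orthonormal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in all dimensions $d\ge2$, the endpoint Strichartz inequality for orthonormal functions conjectured by Frank, Lewin, Lieb and Seiringer, and we reach the optimal summability exponent beyond this endpoint. The dual inequality is an eigenvalue bound of Cwikel--Lieb--Rozenblum type, for which we also prove the matching Weyl law.
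\end{abstract}

\maketitle

\section{Introduction}

In 2014, Frank, Lewin, Lieb and Seiringer \cite{FLLS} extended the Strichartz inequality from one function to an orthonormal system $(u_j)$ in $L^2(\R^d)$. Their bound has the form
\begin{equation}\label{eq:ONS}
\Big\|\sum_j \nu_j\,|e^{it\Delta}u_j|^2\Big\|_{L^p_tL^q_x(\R\times\R^d)}\le C\Big(\sum_j\nu_j^\alpha\Big)^{1/\alpha},
\qquad \frac2p+\frac dq=d,
\end{equation}
with $p,q\ge1$ and a constant independent of the system. We take $\nu_1\ge\nu_2\ge\dots\ge0$ throughout, which is no loss of generality.

For $\alpha=1$, \eqref{eq:ONS} follows from the usual Strichartz inequality (see \cite{KT}) and the triangle inequality. Any larger $\alpha$ expresses the exclusion principle, as in the Lieb--Thirring inequality \cite{LT}. This gain is used, for instance, in the scattering theory of infinite Fermi systems \cite{LS}.

The best value of $\alpha$ changes its nature at the endpoint
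$$
(p_*,q_*)=\Big(\frac{d+1}{d},\frac{d+1}{d-1}\Big).
$$
For $q<q_*$ it is $\alpha=2q/(q+1)$. This was proved in \cite{FLLS} for $q\le1+2/d$, and in the full range by Frank and Sabin \cite{FS}. At the endpoint this formula gives $\alpha=p_*$, but then \eqref{eq:ONS} is false \cite{FLLS}. Frank, Lewin, Lieb and Seiringer conjectured that it becomes true if the $\ell^{p_*}$ norm is replaced by the norm of the Lorentz space $\ell^{p_*,1}$, that is,
\begin{equation}\label{eq:conj}
\Big\|\sum_j \nu_j\,|e^{it\Delta}u_j|^2\Big\|_{L^{p_*}_tL^{q_*}_x}\le C_d\sum_j j^{-\frac1{d+1}}\,\nu_j .
\end{equation}

Bez, Hong, Lee, Nakamura and Sawano \cite{BHLNS} disproved \eqref{eq:conj} for $d=1$, using Kakeya sets. To the best of our knowledge the conjecture has remained open for every $d\ge2$. There is a related gap for $q>q_*$ and $p>1$. In this range \eqref{eq:ONS} is known to hold for $\alpha<p$ and to fail for $\alpha>p$, while for $\alpha=p$ we know only of weak-type substitutes; see \cite{FS2,BHLNS}, and \cite{BLN,BKS} for later developments.

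We settle both questions.

\begin{theorem}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] The endpoint inequality \eqref{eq:conj} holds.
\item[(ii)] If $q>q_*$ and $p>1$, then \eqref{eq:ONS} holds with $\alpha=p$.
\end{enumerate}
\end{theorem}

Neither right side can be improved. We will see that, in both parts and for every sequence $(\nu_j)$, the supremum of the left side over all orthonormal systems is comparable to the right side. Together with \cite{FLLS,FS}, and with \cite{KT} for $p=1$, the theorem determines the exact range of $\alpha$ for all admissible exponents in dimensions $d\ge2$.

Part (i) can be written as an inequality of Lieb--Thirring type. Let $0\le\gamma\le1$ be a trace class operator on $L^2(\R^d)$, and let $\rho_\gamma(t,\cdot)$ be the density of $e^{it\Delta}\gamma e^{-it\Delta}$. Then
\begin{equation}\label{eq:LTform}
\int_\R\Big(\int_{\R^d}\rho_\gamma(t,x)^{\frac{d+1}{d-1}}\dd x\Big)^{\frac{d-1}{d}}\dd t\le C_d\Tr\gamma .
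\end{equation}

The dual formulation concerns the operator
$$
B_V=\int_\R e^{-it\Delta}\,V(t,\cdot)\,e^{it\Delta}\dd t ,
$$
which gives the first-order term of the scattering operator for a time-dependent potential $V$. For a bounded self-adjoint operator $Y$, let $N(\lambda,Y)$ be the dimension of its spectral subspace for $(\lambda,\infty)$. We write $a_+=\max\{a,0\}$, and we denote the X-ray transform of $V(t,\cdot)$ by
$$
\cX V(t,\theta,y)=\int_\R V(t,y+a\theta)\dd a,\qquad \theta\in\mathbb S^{d-1},\ y\in\theta^\perp .
$$

\begin{theorem}\label{thm:dual}
Let $d\ge2$ and let $V\in L^{d+1}_tL^{(d+1)/2}_x$ be real-valued. Then for all $\lambda>0$,
\begin{equation}\label{eq:CLR}
N(\lambda,B_V)\le C_d\,\lambda^{-d-1}\int_\R\Big(\int_{\R^d}|V(t,x)|^{\frac{d+1}{2}}\dd x\Big)^2\dd t .
\end{equation}
Moreover,
\begin{equation}\label{eq:Weyl}
\lim_{\lambda\to0+}\lambda^{d+1}N(\lambda,B_V)=\frac{1}{(d+1)(4\pi)^d}\int_\R\int_{\mathbb S^{d-1}}\int_{\theta^\perp}\big(\cX V(t,\theta,y)\big)_+^{d+1}\dd y\dd\theta\dd t .
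\end{equation}
\end{theorem}

Thus \eqref{eq:CLR} is related to \eqref{eq:Weyl} as the Cwikel--Lieb--Rozenblum inequality is related to Weyl's law for Schr\"odinger operators.

The Schatten bounds in \cite{FS} come from complex interpolation, which meets a logarithmic divergence at the endpoint. Our argument instead resembles the method by which Frank, Hundertmark, Jex and Nam \cite{FHJN}, refining an argument of Rumin \cite{Rumin}, improved the Lieb--Thirring constant. They split the identity with a momentum cutoff $g$ and control the part $1-g$ through its explicit kernel. They choose $g$ to be an average of other cutoffs, so that the remaining part obeys an operator Cauchy--Schwarz inequality. The position of the cutoff is then chosen separately at each point of space. Cutoffs of the same kind occur in the version of Cwikel's argument \cite{Cwikel} given by Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV}. The best such cutoffs were found in \cite{CR}, and the resulting Lieb--Thirring constant has since been improved by a different method \cite{RS}.

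We use a cutoff of this averaged form, in time rather than momentum. Write $B_V=A^*A$ for $V\ge0$, so that $AA^*$ has a kernel depending on two times $t,t'$. The proof has the following steps.
\begin{itemize}
\item We cut the kernel at $|t-t'|\sim L$ with an \emph{average of time windows}. The long-time part is Hilbert--Schmidt, precisely because $d>1$. The short-time part obeys an operator Cauchy--Schwarz inequality.
\item We give each point of space-time its \emph{own time scale}. At the endpoint this scale is $1/V(t,x)$.
\item We \emph{sum over the scales}. For two different scales we place the cutoff close to the longer one, and we control the shorter one by inserting the bound already proved for a single scale. This produces geometric decay in both parts of the kernel, and it is the main new point.
\item Beyond the endpoint we use a \emph{longer time scale}, which takes the usual Strichartz inequality into account.
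\end{itemize}
The aim of dominating an operator by a constant plus a Hilbert--Schmidt operator goes back to \cite{Cwikel}. Decay between distant level sets is also the mechanism behind the endpoint estimate of Keel and Tao \cite{KT}.

\medskip

These steps use very little about $e^{it\Delta}$. Let $X$ be a $\sigma$-finite measure space, $\cH$ a separable Hilbert space and $U(t):\cH\to L^2(X)$ a strongly measurable family of operators. Assume that, for a real number $d>1$ and all $t\neq t'$,
\begin{equation}\label{eq:disp}
\|U(t)\|_{\cH\to L^2}\le1,\qquad \|U(t)U(t')^*\|_{L^1\to L^\infty}\le|t-t'|^{-d/2}.
\end{equation}
A constant in the second bound can be removed by rescaling time. We put $B_V=\int_\R U(t)^*V(t,\cdot)U(t)\dd t$.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:disp} with $d>1$. Let $\frac1r+\frac d{2s}=1$ and $0\le V\in L^r_tL^s_x$.
\begin{enumerate}
\item[(i)] If $s=\frac{d+1}2$, so that $r=d+1$, then $N(\lambda,B_V)\le C_d\,\lambda^{-r}\|V\|^r_{L^r_tL^s_x}$ for all $\lambda>0$.
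\item[(ii)] If $\max\{1,\frac d2\}<s<\frac{d+1}2$, then $\Tr B_V^r\le C_{d,s}\|V\|^r_{L^r_tL^s_x}$.
\end{enumerate}
Consequently, Theorem \ref{thm:main} holds with $U(t)$ in place of $e^{it\Delta}$, provided $q<\infty$.
\end{theorem}

Examples are the harmonic oscillator in $\R^n$, $n\ge2$, on bounded time intervals ($d=n$), the frequency-localized wave propagator in $\R^n$, $n\ge3$ ($d=n-1$), and the Schr\"odinger propagator on $\Z^n$, $n\ge2$ ($d=2n/3$).

A semiclassical limit in \eqref{eq:LTform} gives an endpoint estimate for the kinetic transport equation.

\begin{corollary}\label{cor:kinetic}
For $d\ge2$ and every measurable function $f$ on $\R^d\times\R^d$,
$$
\Big\|\int_{\R^d}|f(x-tv,v)|\dd v\Big\|_{L^{p_*}_tL^{q_*}_x}\le C_d\int_0^\infty\big|\{|f|>\tau\}\big|^{\frac d{d+1}}\dd\tau .
$$
\end{corollary}

The right side is the norm of $L^{p_*,1}$. With the norm of $L^{p_*}$ the inequality is false, as shown by Bennett, Bez, Guti\'errez and Lee \cite{BBGL}.

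We do not determine the best constants in these inequalities. Nor do we treat data in $\dot H^\sigma$ with $\sigma>0$, as studied in \cite{BHLNS,BLN}, where an additional sum over frequencies appears.

\section{Averaging over time windows}\label{sec:windows}

In Sections \ref{sec:windows}--\ref{sec:scale} we assume only \eqref{eq:disp}, with $d>1$. In this section all potentials are non-negative and bounded, and they vanish for large $|t|$.

To such a $V$ we associate the bounded operator
$$
A:\cH\to L^2(\R\times X),\qquad (Au)(t,\cdot)=\sqrt{V(t,\cdot)}\;U(t)u,
$$
so that $A^*A=B_V$. We let $P$ be multiplication by $\1(V>0)$, and we set $v(t)=\int_XV(t,x)\dd x$. An index on $V$ is passed on to $A$, $P$ and $v$.

Let $\chi_{a,L}$ be multiplication by $\1(|t-a|\le L/2)$. For a bounded operator $Y$ on $L^2(\R\times X)$ we define
$$
\cM_L(Y)=\frac1L\int_\R\chi_{a,L}\,Y\,\chi_{a,L}\dd a .
$$
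The map $\cM_L$ preserves operator inequalities, and $\cM_L(P)=P$. It multiplies an integral kernel by $(1-|t-t'|/L)_+$, and therefore it does not increase the Hilbert--Schmidt norm.

The following is an analogue of the averaged momentum decomposition of \cite{FHJN}.

\begin{proposition}\label{prop:split}
Let $V_1,V_2$ be potentials with $v_1,v_2\in L^2(\R)$, and let $L>0$. There is an operator $R=P_1RP_2$ with
\begin{equation}\label{eq:long}
\|R\|_\HS^2\le\frac{2}{d-1}\,L^{1-d}\,\|v_1\|_2\|v_2\|_2
\end{equation}
such that, for every $\eps>0$,
\begin{equation}\label{eq:split}
A_1A_2^*+A_2A_1^*\le\sqrt3\,\Big(\eps\,\cM_{3L}(A_1A_1^*)+\eps^{-1}\cM_L(A_2A_2^*)\Big)+R+R^* .
\end{equation}
\end{proposition}

\begin{proof}
As an operator on $L^2(\R;L^2(X))$, $A_1A_2^*$ has the operator-valued kernel
$$
K(t,t')=\sqrt{V_1(t,\cdot)}\;U(t)U(t')^*\sqrt{V_2(t',\cdot)} .
$$
By \eqref{eq:disp} and the Dunford--Pettis theorem, $U(t)U(t')^*$ has an integral kernel bounded by $|t-t'|^{-d/2}$. Hence
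\begin{equation}\label{eq:K}
\|K(t,t')\|_\HS^2\le|t-t'|^{-d}\,v_1(t)\,v_2(t').
\end{equation}

We use the cutoff
$$
g(\tau)=\int_\R\1(|\tau-a|\le3/2)\,\1(|a|\le1/2)\dd a ,
$$
which satisfies $0\le g\le1$ and equals $1$ on $[-1,1]$. The operator with kernel $g((t-t')/L)K(t,t')$ is
$$
S=\frac1L\int_\R\chi_{a,3L}\,A_1A_2^*\,\chi_{a,L}\dd a .
$$
Let $R=A_1A_2^*-S$. Then $R=P_1RP_2$, and the kernel of $R$ vanishes for $|t-t'|\le L$. By \eqref{eq:K},
$$
\|R\|_\HS^2\le\iint_{|t-t'|>L}|t-t'|^{-d}\,v_1(t)v_2(t')\dd t\dd t' .
$$
Young's convolution inequality now gives \eqref{eq:long}.

To estimate $S$ we apply the Cauchy--Schwarz inequality first in $\cH$ and then in the variable $a$. For $\psi\in L^2(\R\times X)$,
\begin{align*}
|\langle\psi,S\psi\rangle|&\le\frac1L\int_\R\|A_1^*\chi_{a,3L}\psi\|\,\|A_2^*\chi_{a,L}\psi\|\dd a\\
&\le\sqrt{3\,\langle\psi,\cM_{3L}(A_1A_1^*)\psi\rangle}\;\sqrt{\langle\psi,\cM_L(A_2A_2^*)\psi\rangle}.
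\end{align*}
Together with $2xy\le\eps x^2+\eps^{-1}y^2$, this proves \eqref{eq:split}.
\end{proof}

The averaged operators in \eqref{eq:split} only involve the potential on short time intervals.

\begin{lemma}\label{lem:short}
Suppose that $\|B_{V\1_I}\|\le b$ for every time interval $I$ of length $L$. Then $\cM_L(AA^*)\le bP$.
\end{lemma}

\begin{proof}
Let $I=[a-L/2,a+L/2]$. Then
$$
\|\chi_{a,L}AA^*\chi_{a,L}\|=\|A^*\chi_{a,L}A\|=\|B_{V\1_I}\|\le b.
$$
Since $A=PA$, it follows that $\chi_{a,L}AA^*\chi_{a,L}\le b\,\chi_{a,L}P$. We integrate over $a$ and divide by $L$.
\end{proof}

\section{Summing over time scales}\label{sec:sum}

We now consider a potential made of pieces $V_k$, where $V_k$ has a bounded effect over times of order $2^{-k}$. The point of the next bound is that the contributions of the pieces simply add up.

\begin{proposition}\label{prop:sum}
Let $V=\sum_{k\in\Z}V_k$, where $V_k\ge0$ and $V_jV_k=0$ for $j\ne k$, and assume that $B_V$ is bounded. Suppose that for some $\kappa>0$ and $0<\beta\le1$,
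\begin{equation}\label{eq:H}
\|B_{V_k\1_I}\|\le\kappa\,(2^k|I|)^\beta\qquad\text{for all $k$ and all intervals $I$ with $|I|\le3\cdot2^{-k}$.}
\end{equation}
Then, with a constant $C$ depending only on $d$ and $\beta$,
\begin{equation}\label{eq:sum}
N(C\kappa,B_V)\le C\kappa^{-2}\sum_{k\in\Z}2^{k(d-1)}\int_\R\Big(\int_XV_k(t,x)\dd x\Big)^2\dd t .
\end{equation}
\end{proposition}

\begin{proof}
Put $c_k=2^{k(d-1)/2}\|v_k\|_2$ and $M=\sum_kc_k^2$. We may assume that $M<\infty$.

Replacing $V_k$ by $\min\{V_k,m\}\1(|t|\le m)\1(|k|\le m)$ preserves \eqref{eq:H} and does not increase $M$. As $m\to\infty$, the corresponding quadratic forms increase to that of $B_V$. So if $B_V>\lambda$ on a finite-dimensional subspace, the same holds for the truncated potential when $m$ is large. We may therefore assume that only finitely many $V_k$ are non-zero and that they are as in Section \ref{sec:windows}. Terms involving a vanishing $V_k$ are omitted below.

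Since the supports are disjoint, we have $A=\sum_kA_k$ and $\sum_kP_k\le1$. We estimate the blocks of $AA^*=\sum_{j,k}A_jA_k^*$.

\medskip\noindent
\emph{Equal scales.} We apply Proposition \ref{prop:split} to the pair $(V_k,V_k)$ with $L=2^{-k}$ and $\eps=1/\sqrt3$. By Lemma \ref{lem:short} and \eqref{eq:H},
$$
\cM_{3L}(A_kA_k^*)\le3\kappa P_k,\qquad \cM_L(A_kA_k^*)\le\kappa P_k.
$$
Dividing \eqref{eq:split} by two, we obtain
\begin{equation}\label{eq:diag}
A_kA_k^*\le3\kappa P_k+R_k,\qquad\|R_k\|_\HS^2\le\frac2{d-1}\,c_k^2,
\end{equation}
with a self-adjoint operator $R_k=P_kR_kP_k$.

\medskip\noindent
\emph{Different scales.} For $n\ge1$ we apply Proposition \ref{prop:split} to the pair $(V_{k+n},V_k)$ with
$$
L=2^{-k-n/4},\qquad\eps=\eps_n=2^{-n\beta/8}.
$$
Let $R_{k,n}=P_{k+n}R_{k,n}P_k$ be the long-time part. By \eqref{eq:long},
\begin{equation}\label{eq:offlong}
\|R_{k,n}\|_\HS^2\le\frac2{d-1}\,2^{(k+\frac n4)(d-1)}\,2^{-(k+\frac n2)(d-1)}\,c_{k+n}c_k=\frac2{d-1}\,2^{-\frac{n(d-1)}4}\,c_{k+n}c_k .
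\end{equation}
The length $L$ is short for $V_k$, so Lemma \ref{lem:short} and \eqref{eq:H} give
$$
\cM_L(A_kA_k^*)\le\kappa\,\eps_n^2\,P_k .
$$
For $V_{k+n}$ the length $L$ is long, and here we use \eqref{eq:diag} instead. Applying $\cM_{3L}$ to that inequality, we find
$$
\cM_{3L}(A_{k+n}A_{k+n}^*)\le3\kappa P_{k+n}+R'_{k,n},\qquad R'_{k,n}=\cM_{3L}(R_{k+n}).
$$
Note that $R'_{k,n}=P_{k+n}R'_{k,n}P_{k+n}$ and $\|R'_{k,n}\|_\HS\le\|R_{k+n}\|_\HS$. Inserting the last two operator inequalities into \eqref{eq:split} yields
\begin{equation}\label{eq:off}
A_{k+n}A_k^*+A_kA_{k+n}^*\le\sqrt3\,\eps_n\big(3\kappa P_{k+n}+\kappa P_k+R'_{k,n}\big)+R_{k,n}+R_{k,n}^* .
\end{equation}

\medskip\noindent
\emph{Summation.} We add \eqref{eq:diag} over $k$, and \eqref{eq:off} over $k$ and $n\ge1$. This gives
\begin{equation}\label{eq:domination}
AA^*\le C_1\kappa+F,\qquad C_1=3+4\sqrt3\sum_{n\ge1}\eps_n,
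\end{equation}
with the self-adjoint operator
$$
F=\sum_kR_k+\sum_{n\ge1}\Big(\sqrt3\,\eps_n\sum_kR'_{k,n}+\sum_kR_{k,n}+\sum_kR_{k,n}^*\Big).
$$
In each of the sums over $k$, the terms lie in different blocks and are therefore orthogonal in the Hilbert--Schmidt inner product. From \eqref{eq:diag}, \eqref{eq:offlong} and $\sum_kc_{k+n}c_k\le M$ we get
$$
\|F\|_\HS\le C_2\sqrt M,\qquad C_2=\sqrt{\frac2{d-1}}\,\Big(1+\sqrt3\sum_{n\ge1}\eps_n+2\sum_{n\ge1}2^{-\frac{n(d-1)}8}\Big).
$$
Both $C_1$ and $C_2$ are finite, since $\beta>0$ and $d>1$.

Finally, $A^*A$ and $AA^*$ are unitarily equivalent on the orthogonal complements of their kernels. By \eqref{eq:domination} and the variational principle,
$$
N(2C_1\kappa,B_V)=N(2C_1\kappa,AA^*)\le N(C_1\kappa,F)\le\frac{\|F\|_\HS^2}{(C_1\kappa)^2}\le\frac{C_2^2}{C_1^2}\,\kappa^{-2}M .
$$
This proves \eqref{eq:sum}.
\end{proof}

\section{Choice of the time scale}\label{sec:scale}

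In this section we prove Theorems \ref{thm:general} and \ref{thm:main}. We use the Strichartz inequality for a single function \cite[Theorem 1.2]{KT} in its dual form: under \eqref{eq:disp},
\begin{equation}\label{eq:Str}
\|B_V\|\le S_{d,s}\,\|V\|_{L^r_tL^s_x}\qquad\text{if}\quad\frac1r+\frac d{2s}=1,\quad\max\{1,\tfrac d2\}<s<\infty .
\end{equation}
In particular, all the operators $B_V$ below are bounded.

\begin{proof}[Proof of Theorem \ref{thm:general} (i)]
Let $V_k=V\,\1(2^k\le V<2^{k+1})$. Since $\|U(t)\|\le1$, we have $\|B_{V_k\1_I}\|\le2^{k+1}|I|$. Thus \eqref{eq:H} holds with $\kappa=2$ and $\beta=1$. Moreover,
$$
\sum_k2^{k(d-1)}v_k(t)^2\le\Big(\sum_k2^{\frac{k(d-1)}2}v_k(t)\Big)^2\le\Big(\int_XV(t,x)^{\frac{d+1}2}\dd x\Big)^2 .
$$
Proposition \ref{prop:sum} now gives the claim for one value $\lambda=\lambda_0(d)$. For general $\lambda$ we apply this to $\lambda_0V/\lambda$.
\end{proof}

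\begin{remark}
We also have $v_k(t)\le2^{k+1}|\{V(t,\cdot)\ge2^k\}|$. Hence part (i) remains true with $\|V\|^r_{L^r_tL^s_x}$ replaced by
$$
\int_\R\int_0^\infty\tau^d\,\big|\{V(t,\cdot)>\tau\}\big|^2\dd\tau\dd t .
$$
This corresponds to the larger Lorentz space $L^{(d+1)/2,\,d+1}$ in the space variable.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:general} (ii)]
Let $h(t)=\|V(t,\cdot)\|_s$. Times with $h(t)=0$ contribute nothing and will be ignored. We define
$$
w(t,x)=\min\{V(t,x),\,h(t)^r\},\qquad V_k=V\,\1(2^k\le w<2^{k+1}).
$$
To verify \eqref{eq:H}, write $V_k=V_k'+V_k''$ with $V_k'=V_k\1(V\le h^r)$. Then $V_k'\le2^{k+1}$, while $V_k''(t,\cdot)$ vanishes unless $h(t)^r<2^{k+1}$. We bound the first piece as before and the second by \eqref{eq:Str}. For $2^k|I|\le3$ this gives
$$
\|B_{V_k\1_I}\|\le2^{k+1}|I|+S_{d,s}\,(2^{k+1}|I|)^{1/r}\le(6+2S_{d,s})\,(2^k|I|)^{1/r}.
$$
So \eqref{eq:H} holds with $\beta=1/r$ and a constant $\kappa$ independent of $V$. Since
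$$
\sum_k2^{k(d-1)}v_k(t)^2\le\Big(\int_XV\,w^{\frac{d-1}2}\dd x\Big)^2,
$$
Proposition \ref{prop:sum}, applied to $V/\lambda$, yields for all $\lambda>0$
\begin{equation}\label{eq:Phi}
N(C\lambda,B_V)\le C\int_\R\Phi(t,\lambda)^2\dd t,\qquad
\Phi(t,\lambda)=\int_X\frac V\lambda\,\min\Big\{\frac V\lambda,\Big(\frac h\lambda\Big)^r\Big\}^{\frac{d-1}2}\dd x .
\end{equation}

We introduce
$$
z=\frac Vh\Big(\frac h\lambda\Big)^{1-r},\qquad\varphi(z)=\min\big\{z^{\frac{d+1}2-s},\,z^{1-s}\big\}.
$$
Then $V/\lambda=(h/\lambda)^rz$, and the integrand of $\Phi$ equals
$$
\Big(\frac h\lambda\Big)^{\frac{r(d+1)}2}z^s\,\varphi(z)=\Big(\frac h\lambda\Big)^{\frac r2}\Big(\frac Vh\Big)^s\varphi(z),
$$
where we used $s+rd/2=rs$. For fixed $t$, the measure $(V/h)^s\dd x$ has total mass one, and $z$ is proportional to $\lambda^{r-1}$. By Jensen's inequality and Fubini's theorem,
$$
\int_0^\infty\lambda^{r-1}\,\Phi(t,\lambda)^2\dd\lambda\le\frac{h(t)^r}{r-1}\int_0^\infty\varphi(z)^2\,\frac{\dd z}z .
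$$
The last integral is finite because $1<s<(d+1)/2$. With \eqref{eq:Phi} we conclude that
$$
\Tr B_V^r=r\int_0^\infty\lambda^{r-1}N(\lambda,B_V)\dd\lambda\le C_{d,s}\int_\R h(t)^r\dd t. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of the last claim in Theorem \ref{thm:general}]
The family $e^{it\Delta}$ satisfies \eqref{eq:disp}, so it suffices to treat a general $U(t)$. Let $r$ and $s$ be the conjugate exponents of $p$ and $q$. The scaling condition in \eqref{eq:ONS} becomes $\frac1r+\frac d{2s}=1$. The case $q=q_*$ corresponds to part (i) of Theorem \ref{thm:general}, and the case $q_*<q<\infty$, $p>1$ to part (ii).

Let $\rho=\sum_j\nu_j|U(t)u_j|^2$, and let $V\ge0$ with $\|V\|_{L^r_tL^s_x}\le1$. Denote by $\mu_1\ge\mu_2\ge\dots$ the eigenvalues of the compact operator $B_V$. By the variational principle, $\sum_{j\le J}\langle u_j,B_Vu_j\rangle\le\sum_{j\le J}\mu_j$ for every $J$. Summation by parts then gives
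\begin{equation}\label{eq:duality}
\iint V\rho\dd x\dd t=\sum_j\nu_j\langle u_j,B_Vu_j\rangle\le\sum_j\nu_j\mu_j .
\end{equation}
In the first case $\mu_j\le Cj^{-1/(d+1)}$. In the second case $\sum_j\mu_j^r\le C$, and we use H\"older's inequality. Taking the supremum over $V$ completes the proof.
\end{proof}

The bound \eqref{eq:CLR} follows from Theorem \ref{thm:general} (i) and $B_V\le B_{|V|}$. To obtain \eqref{eq:LTform}, we apply \eqref{eq:conj} to the eigenvalues $\nu_j\le1$ of $\gamma$. With $n=\Tr\gamma$,
$$
\sum_jj^{-\frac1{d+1}}\nu_j\le\sum_{j\le n}j^{-\frac1{d+1}}+n^{-\frac1{d+1}}\sum_{j>n}\nu_j\le3\,n^{\frac d{d+1}} .
$$

\section{Weyl asymptotics and optimality}

From now on $U(t)=e^{it\Delta}$ and $d\ge2$ is an integer. Let $W(V)$ denote the right side of \eqref{eq:Weyl}. We first treat smooth potentials by computing moments. Bulger and Pushnitski \cite{BP} used a moment method in a similar way to obtain the X-ray transform in the high-energy limit of the stationary scattering matrix.

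\begin{proposition}\label{prop:smooth}
The asymptotics \eqref{eq:Weyl} hold if $V$ is real-valued and its Fourier transform $\widehat V(\tau,k)=\iint V(t,x)e^{-i(t\tau+x\cdot k)}\dd x\dd t$ belongs to $C_c^\infty(\R^{1+d})$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $V$ and $d$. In momentum space, $B_V$ has the kernel
$$
b(\xi,\eta)=(2\pi)^{-d}\,\widehat V(|\eta|^2-|\xi|^2,\xi-\eta).
$$
Choose $K$ such that $\widehat V$ is supported in $\{|\tau|\le K,\ |k|\le K\}$. If $b(\xi,\eta)\ne0$, then $|\eta-\xi|\le K$ and $\big||\eta|-|\xi|\big|\le K/|\xi|$. Therefore
\begin{equation}\label{eq:Schur}
\int_{\R^d}\big(|b(\xi,\eta)|+|b(\xi,\eta)|^2\big)\dd\eta\le\frac C{1+|\xi|}.
\end{equation}

Fix $0<\eps<1$ and let $\Lambda=1/\lambda$ be large. We decompose
$$
\Lambda B_V=Y+Y_>+Y_<
$$
into self-adjoint operators by restricting the kernel $\Lambda b$ to three regions. For $Y$, both $|\xi|$ and $|\eta|$ lie in $[\eps\Lambda,\Lambda/\eps]$. For $Y_>$, at least one of them exceeds $\Lambda/\eps$. The operator $Y_<$ is the rest. By \eqref{eq:Schur} and the Schur test, for large $\Lambda$,
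\begin{equation}\label{eq:Ybounds}
\|Y\|\le C/\eps,\qquad\|Y_>\|\le C\eps,\qquad\|Y_<\|_\HS^2\le C\eps^{d-1}\Lambda^{d+1}.
\end{equation}

The operator $Y$ is Hilbert--Schmidt. For $m\ge2$ we have, with $\xi_{m+1}=\xi_1$,
$$
\Tr Y^m=\Lambda^m\int_{\eps\Lambda\le|\xi_i|\le\Lambda/\eps}\ \prod_{i=1}^mb(\xi_i,\xi_{i+1})\dd\xi_1\cdots\dd\xi_m .
$$
Put $\xi_1=\Lambda\zeta$ and $\theta=\zeta/|\zeta|$. For $2\le i\le m$, write $\xi_i=\xi_1+k_i+a_i\theta$ with $k_i\in\theta^\perp$, and let
$$
\tau_i=|\xi_i|^2-|\xi_1|^2=2\Lambda|\zeta|a_i+a_i^2+|k_i|^2 .
$$
On the support of the integrand, $|k_i|$, $|a_i|$ and $|\tau_i|$ are at most $mK$. Hence $a_i=O(1/\Lambda)$, and for large $\Lambda$ we may use $\tau_i$ as a variable in place of $a_i$, with $\dd a_i=(2\Lambda|\zeta|+2a_i)^{-1}\dd\tau_i$. By dominated convergence, $\Lambda^{-d-1}\Tr Y^m$ tends to
$$
(2\pi)^{-dm}\int_{\eps<|\zeta|<1/\eps}(2|\zeta|)^{1-m}\bigg(\int\prod_{i=1}^m\widehat V(\tau_{i+1}-\tau_i,k_i-k_{i+1})\prod_{i=2}^m\dd\tau_i\dd k_i\bigg)\dd\zeta,
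$$
where $(\tau_1,k_1)=(\tau_{m+1},k_{m+1})=0$.

The restriction of $\widehat V$ to $\R\times\theta^\perp$ is the Fourier transform of $(t,y)\mapsto\cX V(t,\theta,y)$. The inner integral is the $m$-fold convolution of this restriction, evaluated at the origin. It therefore equals $(2\pi)^{d(m-1)}\iint(\cX V)^m\dd y\dd t$. Thus
\begin{equation}\label{eq:moments}
\lim_{\Lambda\to\infty}\Lambda^{-d-1}\Tr Y^m=\int_\R\mu^m\dd\omega_\eps(\mu),\qquad m\ge2,
\end{equation}
where $\omega_\eps$ is the image of the measure $(2\pi)^{-d}\,2|\zeta|\,\1(\eps<|\zeta|<1/\eps)\dd y\dd t\dd\zeta$ under the bounded function $\cX V/(2|\zeta|)$.

Let $\mu_j$ be the eigenvalues of $Y$. The measures $\Lambda^{-d-1}\sum_j\mu_j^2\,\delta_{\mu_j}$ are supported in a fixed compact interval. By \eqref{eq:moments} and the Weierstrass theorem, they converge weakly to $\mu^2\dd\omega_\eps(\mu)$. The limit has no atoms in $(0,\infty)$, as one sees by integrating over $|\zeta|$ first. Hence, for every $c>0$,
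\begin{equation}\label{eq:limitY}
\lim_{\Lambda\to\infty}\Lambda^{-d-1}N(c,Y)=\omega_\eps\big((c,\infty)\big).
\end{equation}
Using polar coordinates for $\zeta$, we find
$$
\lim_{\eps\to0}\omega_\eps\big((c,\infty)\big)=\frac1{(2\pi)^d}\iiint\int_0^{(\cX V)_+/(2c)}2\varrho^d\dd\varrho\dd y\dd\theta\dd t=c^{-d-1}\,W(V).
$$

It remains to remove $Y_>$ and $Y_<$. We use Weyl's inequality
\begin{equation}\label{eq:Weylineq}
N(c_1+c_2,Z_1+Z_2)\le N(c_1,Z_1)+N(c_2,Z_2).
\end{equation}
Let $0<\delta<1$, and let $\eps$ be so small that $\|Y_>\|\le\delta/2$. Then \eqref{eq:Ybounds} gives
$$
N\big(\delta,\pm(Y_>+Y_<)\big)\le C\delta^{-2}\eps^{d-1}\Lambda^{d+1}=:E.
$$
Consequently,
$$
N(1+\delta,Y)-E\le N(\lambda,B_V)\le N(1-\delta,Y)+E .
$$
We divide by $\Lambda^{d+1}$ and use \eqref{eq:limitY}. Letting $\Lambda\to\infty$, then $\eps\to0$ and finally $\delta\to0$ proves the proposition.
\end{proof}

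\begin{proof}[Proof of Theorem \ref{thm:dual}]
Only \eqref{eq:Weyl} is left, and we obtain it by the usual approximation argument. Write $\|\cdot\|$ for the norm of $L^{d+1}_tL^{(d+1)/2}_x$. The inequality of Drury and Christ \cite{Drury,Christ} states that
$$
\int_{\mathbb S^{d-1}}\int_{\theta^\perp}\Big|\int_\R f(y+a\theta)\dd a\Big|^{d+1}\dd y\dd\theta\le C_d\,\|f\|_{L^{(d+1)/2}(\R^d)}^{d+1}.
$$
It shows that $W$ is finite and continuous with respect to $\|\cdot\|$.

Let $V'$ be as in Proposition \ref{prop:smooth}; such functions are dense. By \eqref{eq:Weylineq} and \eqref{eq:CLR}, every limit point of $\lambda^{d+1}N(\lambda,B_V)$ as $\lambda\to0+$ lies between
$$
(1+\delta)^{-d-1}W(V')-C_d\,\delta^{-d-1}\|V-V'\|^{d+1}
$$
and
$$
(1-\delta)^{-d-1}W(V')+C_d\,\delta^{-d-1}\|V-V'\|^{d+1}.
$$
We let $V'\to V$ and then $\delta\to0$.
\end{proof}

We can now justify the claim of optimality made after Theorem \ref{thm:main}.

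For part (i), fix a non-zero $V\ge0$ in $L^{d+1}_tL^{(d+1)/2}_x$. Then $W(V)>0$, so by \eqref{eq:Weyl} the eigenvalues of $B_V$ satisfy $\mu_j\ge cj^{-1/(d+1)}$ for all $j$. If the $u_j$ are the corresponding eigenfunctions, equality holds in \eqref{eq:duality}. By H\"older's inequality, the left side of \eqref{eq:conj} is then at least $c'\sum_jj^{-1/(d+1)}\nu_j$.

For part (ii) we recall the known argument by time translation \cite{FS2,BHLNS}. Let $u$ be normalized, with Fourier support in the unit ball. The functions $u_j=e^{-ij\Delta}(e^{3ijx_1}u)$ are orthonormal, and $|e^{it\Delta}u_j|$ is a spatial translate of $|e^{i(t-j)\Delta}u|$. Keeping only the $j$-th term for $j<t<j+1$, we see that the left side of \eqref{eq:ONS} is at least $c(\sum_j\nu_j^p)^{1/p}$.

\section{The kinetic transport equation}

The passage from orthonormal systems to transport equations is well known; see \cite{BHLNS}. We carry it out with coherent states.

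\begin{proof}[Proof of Corollary \ref{cor:kinetic}]
By the layer cake formula and Minkowski's inequality, it suffices to consider $f=\1_\Omega$ with $|\Omega|<\infty$. Put $\varrho(t,x)=\int\1_\Omega(x-tv,v)\dd v$.

Let $u$ be a normalized Gaussian and $u_{y,\xi}(x)=e^{i\xi\cdot x}u(x-y)$. For $\Lambda>0$ consider
$$
\gamma=(2\pi)^{-d}\iint_{\Lambda\Omega}|u_{y,\xi}\rangle\langle u_{y,\xi}|\dd y\dd\xi .
$$
Then $0\le\gamma\le1$ and $\Tr\gamma=(2\pi)^{-d}\Lambda^{2d}|\Omega|$. We have $|e^{it\Delta}u_{y,\xi}(x)|^2=G_t(x-y-2t\xi)$, where $G_t=|e^{it\Delta}u|^2$ is a probability density. Therefore
$$
\rho_\gamma(t,\Lambda x)=(2\pi)^{-d}\Lambda^d\,\big(G_{t,\Lambda}*\varrho(2t,\cdot)\big)(x),\qquad G_{t,\Lambda}(x)=\Lambda^dG_t(\Lambda x).
$$
Since $dp_*+dp_*/q_*=2d$, the powers of $\Lambda$ cancel in \eqref{eq:LTform}, and we obtain
$$
\int_\R\big\|G_{t,\Lambda}*\varrho(2t,\cdot)\big\|_{q_*}^{p_*}\dd t\le C_d\,|\Omega| .
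$$
For each $t$, the convolution tends to $\varrho(2t,\cdot)$ in $L^1(\R^d)$ as $\Lambda\to\infty$. Fatou's lemma, applied in $x$ and then in $t$, gives $\|\varrho\|_{L^{p_*}_tL^{q_*}_x}^{p_*}\le C_d|\Omega|$, which is the claim.
\end{proof}

\end{document}
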